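\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\br}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ba}{\backslash}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\tr}{\op{tr}}
\newcommand{\Jac}{\op{Jac}}
\newcommand{\hgt}{\op{ht}}
\newcommand{\inj}{\op{inj}}
\newcommand{\Av}{\op{Av}_T}

\begin{document}

\title[Lipschitz stability of orbit closures]{Lipschitz stability of Benoist-Quint's orbit closure theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be a lattice in a non-compact simple Lie group $G$, and let $\cS\subset G$ be a finite set generating a Zariski dense subgroup. We show that every invariant subset of $\Delta\ba G$ is still finite or dense when the translations by $\cS$ are replaced by arbitrary maps close to them in the Lipschitz norm. These maps need not be $C^1$, and need not preserve any measure. Their random walk has exactly one non-atomic stationary probability measure, which is equivalent to the Haar measure. We prove the same near ergodic, volume preserving, expanding actions on closed manifolds. The main tool is a convexity property of the mutual information of a Gaussian channel.
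\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a connected non-compact simple real Lie group with finite center, and $\Delta<G$ a lattice, not necessarily cocompact. Let $\cS\subset G$ be a finite set generating a subgroup whose adjoint image is Zariski dense over $\br$. Give $M=\Delta\ba G$ the metric induced by a left invariant Riemannian metric on $G$, and set $g_s(x)=xs$ for $s\in\cS$.

We call a tuple $(f_s)_{s\in\cS}$ an \emph{$\e$-perturbation} of $(g_s)$ if
$$f_s(x)=g_s(\exp_x v_s(x)),$$
where the $v_s$ are Lipschitz vector fields with $\|v_s\|_\infty+\|\nabla v_s\|_\infty\le\e$. Our main result is the following.

\begin{theorem}\label{mt}
There exists $\e>0$ such that, for any $\e$-perturbation $(f_s)$, any set $E\subset\Delta\ba G$ satisfying $f_s(E)\subset E$ for all $s\in\cS$ is finite or dense.
\end{theorem}

The case $\e=0$ is due to Benoist-Quint \cite{BQ}. For cocompact lattices in $\op{SO}^\circ(d,1)$, Lee-Oh \cite{LO} deduced that case from the dynamics of unipotent flows. Both proofs end with an invariance under unipotent elements of $G$. No such symmetry survives a perturbation. A Lipschitz map need not even have a derivative at the points of $E$.

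The Lipschitz norm cannot be replaced by a $C^\alpha$ norm with $\alpha<1$, or by a $W^{1,p}$ norm with $p<\infty$. To see this, take $\cS\subset\Delta$, and choose compactly supported diffeomorphisms $\varphi_s$ of $\op{Lie}(G)$ equal to $\op{Ad}(s)$ near $0$. Rescale them into the ball of radius $r$ around $[e]$. As $r\to0$, the maps $g_s\varphi_s$ tend to $g_s$ in all these weaker norms, but they fix a neighborhood of $[e]$ pointwise.

We deduce Theorem \ref{mt} from a statement on random walks, which also holds outside the homogeneous setting. Let $\mu$ be a probability measure with full support on a finite set $\cS$. Write $\mu^k$ for the product measure on words of length $k$, and $g_w=g_{s_k}\circ\cdots\circ g_{s_1}$ for $w=s_1\cdots s_k$. A tuple $(g_s)$ of $C^1$ diffeomorphisms of a Riemannian manifold $M$ is called \emph{expanding} if there exists $\ell\ge1$ such that, for both choices of sign,
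\begin{equation}\label{ue}
\sum_w\mu^\ell(w)\log\Jac\big(D_x(g_w^{\pm1})|_W\big)\ge1
\end{equation}
for all $x\in M$ and all subspaces $0\ne W\subsetneq T_xM$. We consider two cases:
\begin{itemize}
\item[(H)] $M=\Delta\ba G$ and $(g_s)$ are as in Theorem \ref{mt};
\item[(C)] $M$ is a closed connected Riemannian manifold of dimension at least $2$, and $(g_s)$ is an expanding tuple of volume preserving $C^1$ diffeomorphisms generating an ergodic action.
\end{itemize}
Let $m$ be the volume, normalized to have mass one. A probability measure $\nu$ is \emph{stationary} for $(f_s)$ if $\nu=\sum_s\mu(s)(f_s)_*\nu$.

\begin{theorem}\label{dm}
In cases {\rm(H)} and {\rm(C)}, there exist $\e_0,C>0$ such that the following hold for any $\e$-perturbation $(f_s)$ with $\e\le\e_0$.
\begin{enumerate}
\item There is a unique non-atomic stationary measure $\nu_f$. We have $\nu_f=hm$, with $h>0$ almost everywhere and $\|h-1\|_{L^2}\le C\e$.
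\item If the forward orbit of $x\in M$ is infinite, then
$$\frac1k\sum_{j=0}^{k-1}\sum_w\mu^j(w)\,\delta_{f_w(x)}\to\nu_f\quad\text{as }k\to\infty.$$
\item If $F_j$ are finite invariant sets with $\#F_j\to\infty$, then the uniform measures on $F_j$ converge to $\nu_f$. In particular, unless $\nu_f$ is invariant, there are only finitely many finite orbits.
\item Any forward invariant subset of $M$ is finite or dense.
\end{enumerate}
\end{theorem}

Earlier non-linear results concern diffeomorphisms. For volume preserving maps of surfaces they are due to Brown-Rodriguez Hertz \cite{BR} and Chung \cite{Ch}. Brown-Eskin-Filip-Rodriguez Hertz \cite{BEFR} classified stationary measures without zero Lyapunov exponents for uniformly expanding, volume preserving $C^\infty$ maps in any dimension; note that the actions in (H) do have zero exponents. Perturbations that do not preserve volume were treated on surfaces by Brown-Lee-Obata-Ruan \cite{BLOR}. For smooth maps in any dimension, DeWitt-Dolgopyat \cite{DD} obtained a spectral gap and an absolutely continuous stationary measure, without excluding singular ones. See also \cite{DDZ} concerning the ergodicity hypothesis in (C).

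The closest work is that of B\'enard-Zhang \cite{BZ}, who prove rigidity and equidistribution for random diffeomorphisms near volume preserving ones. Their examples include perturbations of Zariski dense walks on tori and on compact quotients of $\op{SO}(2,1)$ and $\op{SO}(3,1)$. Theorem \ref{dm} covers every $G$ and every lattice, and requires only Lipschitz regularity. We do not obtain a rate of convergence in (2), nor remove the average.

\medskip
\noindent{\bf On the proofs.}
We follow the plan of \cite{BFLM} and \cite{BH}: show that a non-atomic stationary measure $\nu$ has positive dimension, improve its regularity, and finish with a spectral gap. The main new step is the second, where we use no sum-product or projection theorem.

Observe a $\nu$-random point through a small Gaussian noise whose shape is given by an inner product $q$. We show that the information obtained, averaged over scales, is a geodesically convex function of $q$. Its second derivative in a direction $A$ is the mean of $\frac14\|[A,S]\|^2$, where $S$ is the conditional covariance of the noise (Proposition \ref{convex}). We then choose a metric which is nearly the barycenter of its own pullbacks. For this metric, convexity says that a random step increases the information, whereas stationarity says that it cannot. Hence $S$ is nearly scalar, and this forces a definite part of $\nu$ to look like volume at arbitrarily small scales. The perturbation causes only a small error, since this information is monotone under distance increasing maps.

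That monotonicity is a theorem of Aishwarya-Li \cite{AL}. The differentiation formulas in Lemma \ref{calc} are known from information theory \cite{GSV,PP} and from Eldan's stochastic localization \cite{El}; we include short proofs. Averaging entropy over scales is standard in fractal geometry, see \cite{HS}. For the spectral gap we use that bi-Lipschitz maps preserve the space of exact $1$-forms, a device familiar from \cite{DS}.

\section{Notations and background}
We treat (H) and (C) together, and set $n=\dim M$. Unless indicated otherwise, constants $c,C>0$ depend only on $M$, $(g_s)$ and $\mu$, and may change from line to line. Matrices carry the Hilbert-Schmidt norm, and $B^\circ$ denotes the traceless part of $B$. Signed measures carry the total variation norm. We write $\E_{\mu^k}$ for the average over a word $w$ of law $\mu^k$, and $\inj(x)$ for the minimum of $1$ and the injectivity radius of $M$ at $x$.

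Put $\tilde M=G$ in case (H) and $\tilde M=M$ in case (C). Then $\tilde M$ has bounded geometry, and the derivatives of the lifts of $g_s^{\pm1}$ are bounded and uniformly continuous. For small $\e$, the map $x\mapsto\exp_xv_s(x)$ is a $(1+C\e)$-bi-Lipschitz homeomorphism. Hence the following hold for a fixed word $w$ and all sufficiently small $\e$.
\begin{itemize}
\item[(P1)] The map $f_w$ is a $C_w$-bi-Lipschitz homeomorphism, $d(f_wx,g_wx)\le C_w\e$, and $|\Jac f_w-1|\le C_w\e$ almost everywhere. Here $w$ may also contain inverse letters.
\item[(P2)] Given $\delta>0$, there exists $r>0$ such that, if $\e$ is small in terms of $\delta$, then for every $x\in\tilde M$ the lift of $f_w$, read in normal coordinates at $x$ and $g_wx$, differs from $D_xg_w$ by a $\delta$-Lipschitz map on the ball of radius $r$.
\end{itemize}
Since $\inj(f_wx)\ge c_w\inj(x)$, property (P2) also describes $f_w$ on the ball $B(x,r\inj(x))$ of $M$ when $r$ is small.

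A Riemannian metric on $M$ is called \emph{admissible} if it comes from a left invariant metric in case (H), and if it is continuous in case (C). This class is preserved by the maps $g_s^{\pm1}$. We denote the given metric by $q_0$.

\begin{lemma}\label{hom}
In case {\rm(H)}, the action is ergodic and $(g_s)$ is expanding.
\end{lemma}
\begin{proof}
The group generated by $\cS$ is unbounded, so it acts ergodically by the Howe-Moore theorem. In the left invariant trivialization, $Dg_s=\op{Ad}(s)^{-1}$. For $0<j<n$, write $\wedge^j\op{Lie}(G)=V_0\oplus V_1$, where $V_0$ is the space of $G$-fixed vectors and $V_1$ is its invariant complement. By Furstenberg's theorem (see \cite[Section 4]{EM}),
$$\E_{\mu^k}\log\|(Dg_w)^{\pm1}v\|\ge ck+\log\|v\|$$
for all large $k$, uniformly in $0\neq v\in V_1$. As $\op{Lie}(G)$ has no proper non-zero ideal, the compact set of decomposable unit vectors misses $V_0$. Its projection to $V_1$ is therefore bounded away from $0$, which gives \eqref{ue}.
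\end{proof}

We use the height function of Eskin-Margulis \cite{EM}. In case (H), there exist a proper continuous function $\hgt:M\to[1,\infty)$, an integer $k_0$, and constants $a<1$ and $b$ such that
\begin{equation}\label{em}
\E_{\mu^{k_0}}\hgt(g_wx)\le a\hgt(x)+b,\qquad \hgt(y)\le C\hgt(x)\ \text{ if }d(x,y)\le1.
\end{equation}
The second property holds because their function is built from powers of norms of vectors in linear representations of $G$. By iteration, $a$ can be made as small as we wish. When $M$ is compact, we take $\hgt=1$.

While $\hgt(x)$ is large, some word of length $k_0$ reduces it by a definite factor and moves $x$ by a bounded distance. Also, $\inj$ changes by a bounded factor on unit balls. Hence, for a fixed $x_0\in M$,
\begin{equation}\label{inj}
d(x,x_0)\le C+C\log\hgt(x),\qquad\inj(x)\ge ce^{-Cd(x,x_0)}.
\end{equation}

Finally, $I(\cdot\,;\cdot)$ denotes mutual information. Let $\xi,U$ be discrete random variables, $V$ a random vector, and $N$ an independent standard Gaussian vector. Then
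\begin{equation}\label{lsc}
\lim_{r\to0}I(\xi;(U,V+rN))=I(\xi;(U,V)).
\end{equation}
One inequality is data processing, and the other is the lower semicontinuity of $I$ under convergence in law.

\section{Non-concentration of stationary measures}
This section adapts the drift argument of \cite{EM,BQ} to perturbed maps.

\begin{lemma}\label{two}
There exist $\kappa,C>0$ such that, for all small $\e$ and all $x\ne y$ in $M$,
$$\limsup_{k\to\infty}\E_{\mu^k}\hgt(f_wx)\le C,\qquad\limsup_{k\to\infty}\E_{\mu^k}\,d(f_wx,f_wy)^{-\kappa}\le C.$$
\end{lemma}
\begin{proof}
Taking $a$ small in \eqref{em} and using (P1), we get $\E_{\mu^{k_0}}\hgt(f_wx)\le\frac12\hgt(x)+C$. Since one step changes $\hgt$ by a bounded factor, the first claim follows.

For $w$ of law $\mu^\ell$, put $Z=\log(d(f_wx,f_wy)/d(x,y))$. Then $|Z|\le C$. By (P2) and \eqref{ue}, there exists $r>0$ such that $\E Z\ge1/2$ whenever $d(x,y)\le r\inj(x)$. For such pairs, $\E e^{-\kappa Z}\le1-\kappa/4$ if $\kappa$ is small. For all other pairs, \eqref{inj} gives $d(x,y)^{-\kappa}\le C\hgt(x)$ if $\kappa$ is small. Therefore
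$$\E_{\mu^\ell}\,d(f_wx,f_wy)^{-\kappa}\le(1-\kappa/4)\,d(x,y)^{-\kappa}+C\hgt(x).$$
Iterating and using the first claim proves the second along multiples of $\ell$. The remaining values of $k$ follow from (P1).
\end{proof}

\begin{corollary}\label{frost}
For small $\e$, any stationary measure $\nu$ satisfies $\int\hgt\,d\nu\le C$ and, for any Borel set $B$ of diameter at most $r$,
$$\nu(B)^2\le Cr^\kappa+\sum_{x\in M}\nu(\{x\})^2.$$
\end{corollary}
\begin{proof}
For all $k$ and $R$, stationarity and Jensen's inequality give
\begin{align*}
\int\min(\hgt,R)\,d\nu&\le\int\min\big(\E_{\mu^k}\hgt(f_wx),R\big)\,d\nu(x),\\
\nu(B)^2&\le\E_{\mu^k}\,\nu(f_w^{-1}B)^2\le\iint\mu^k\{w:d(f_wx,f_wy)\le r\}\,d\nu(x)\,d\nu(y).
\end{align*}
The integrands are bounded. Let $k\to\infty$ and apply Lemma \ref{two}, together with Markov's inequality off the diagonal. Then let $R\to\infty$.
\end{proof}

\section{Balanced metrics}
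Let $\mathcal Q_x$ be the space of inner products on $T_xM$ with the same volume as $q_0$. For $p,p'\in\mathcal Q_x$, write $p'=p(e^A\cdot,\cdot)$, where $A=\log_pp'$ is traceless and $p$-self-adjoint. With the distance $d(p,p')=\|A\|$, computed using $p$, the space $\mathcal Q_x$ is the Hadamard manifold $\op{SL}_n(\br)/\op{SO}(n)$.

A finitely supported random point $p_w\in\mathcal Q_x$ has a barycenter $p$, characterized by $\E\log_pp_w=0$. It is $1$-Lipschitz for the $L^1$-Wasserstein distance, and for every $o\in\mathcal Q_x$,
\begin{equation}\label{bar}
d(p,o)\le\E\,d(p_w,o),\qquad d(p,o)^2+\E\,d(p_w,p)^2\le\E\,d(p_w,o)^2;
\end{equation}
see \cite{St}. Let $\mathcal Q(D)$ be the set of admissible metrics $q$ with $q_x\in\mathcal Q_x$ and $d(q_x,(q_0)_x)\le D$ for all $x$. It is complete for the uniform distance.

\begin{proposition}\label{bal}
There exist $D,c>0$ and a finite convex combination $\rho$ of the measures $\mu^k$, giving positive weight to $\mu^0$ and $\mu^1$, with the following property. For every $\delta>0$ there exists $q\in\mathcal Q(D)$ such that, at every point of $M$, the operators $A_w=\log_q(g_w^*q)$ satisfy
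$$\|\E_\rho A_w\|\le\delta\quad\text{and}\quad\E_\rho\|[A_w,B]\|^2\ge c\|B^\circ\|^2$$
for all $q$-self-adjoint $B$.
\end{proposition}
\begin{proof}
For a measure $\rho$ on words, let $\mathsf B_\rho q$ be the pointwise barycenter of the metrics $g_w^*q$. The map $\mathsf B_\rho$ is $1$-Lipschitz. At a point $x$, we use an orthonormal frame to identify $o=(q_0)_x$ with the identity matrix, and write $o_w=(g_w^*q_0)_x$ and $p_w=(g_w^*q)_x$. For $q\in\mathcal Q(D)$ we have $d(p_w,o_w)\le D$. Iterating \eqref{ue} gives
\begin{equation}\label{ue2}
\E_{\mu^{L\ell}}\log\det(o_w|_W)\ge2L\qquad(L\ge1,\ 0\ne W\subsetneq\br^n).
\end{equation}

\noindent{\bf Step 1.} Set $c_0=n^{-1/2}$. We claim that $\mathsf B_{\mu^\ell}$ maps $\mathcal Q(D)$ into $\mathcal Q(D-c_0)$ for all large $D$.

Suppose not. Along a sequence $D\to\infty$, we then have configurations whose barycenter $p$ satisfies $d(p,o)>D-c_0$. As $d(p_w,o)\le D+C$, \eqref{bar} gives $d(p_w,p)=O(\sqrt D)$. Passing to a subsequence, the points $o_w$ converge, and $p$ and all the $p_w$ converge to the same point at infinity. This point is the end of a ray $t\mapsto e^{tB}$, with $B$ symmetric, traceless and of norm one. Let $b_1\le\dots\le b_n$ be the eigenvalues of $B$, and $W_j$ the span of its first $j$ eigenvectors. The Busemann function of the ray is
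$$\mathsf b(p')=\sum_{j=1}^{n-1}(b_{j+1}-b_j)\log\det(p'|_{W_j}).$$
By \eqref{ue2}, $\E\,\mathsf b(o_w)\ge2(b_n-b_1)\ge2c_0$. Since $d(p_w,o_w)-d(p_w,o)-\mathsf b(o_w)\to0$, \eqref{bar} gives $d(p,o)\le D-c_0$ for large $D$, a contradiction. Fix $D$ as in the claim.

\noindent{\bf Step 2.} Fix an integer $L>\sqrt nD$. We claim that
$$\E_{\mu^{L\ell}}\|[A_w,B]\|^2\ge c\|B^\circ\|^2\quad\text{for all }q\in\mathcal Q(D).$$
The configurations $(p,(o_w),(p_w))$ with $d(o_w,o)\le C$, $d(p,o)\le D$ and $d(p_w,o_w)\le D$ which satisfy \eqref{ue2} for this $L$ form a compact set. So it suffices to show that, for each of them, no non-scalar $p$-self-adjoint $B$ commutes with all $A_w=\log_pp_w$. If one did, an eigenspace $W$ of $B$ would be invariant under every $A_w$. As $\log\det(\cdot|_W)$ is $\sqrt n$-Lipschitz,
$$\E\tr(A_w|_W)=\E\log\frac{\det(p_w|_W)}{\det(p|_W)}\ge2L-2\sqrt nD>0.$$
The same holds for the $p$-orthogonal complement of $W$. This contradicts $\tr A_w=0$.

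\noindent{\bf Step 3.} Put $\rho=(1-3\eta)\mu^\ell+\eta(\mu^0+\mu^1+\mu^{L\ell})$. By Step 1, we can fix $\eta>0$ so small that $\mathsf B_\rho$ preserves $\mathcal Q(D)$. For $0<\eta'<1$, follow $\mathsf B_\rho$ by the geodesic contraction towards $q_0$ of ratio $1-\eta'$. The result is a strict contraction of $\mathcal Q(D)$, and its fixed point $q$ satisfies $d(q,\mathsf B_\rho q)\le\eta'D$. The vector field $p\mapsto\E_\rho\log_pp_w$ vanishes at the barycenter and is uniformly Lipschitz on bounded sets. Hence $\|\E_\rho A_w\|\le\delta$ for small $\eta'$. The second inequality follows from Step 2.
\end{proof}

We fix $\rho$ and $D$ for the rest of the paper; they do not depend on $\delta$. Any stationary measure satisfies $\nu=\E_\rho(f_w)_*\nu$.

\section{Spectral gap for the perturbed maps}
\begin{proposition}\label{gap}
There exists $c>0$ such that, for all small $\e$ and all real $\psi\in L^2(m)$ of mean zero,
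$$\sum_{s\in\cS}\|\psi\circ f_s-\psi\|_2^2\ge c\|\psi\|_2^2.$$
\end{proposition}
\begin{proof}
Suppose not. Then there are $\e_j$-perturbations with $\e_j\to0$, and unit vectors $\psi_j$ of mean zero, such that $\|\psi_j\circ f_w-\psi_j\|_2\to0$ for every word $w$ in $\cS\sqcup\cS^{-1}$. We omit the index $j$ from $f_w$. By (P1), any weak limit of $\psi_j$ is invariant under all $g_s$. Hence $\psi_j\to0$ weakly, by ergodicity.

\noindent{\bf Step 1.} We claim that the measures $\pi_j=\psi_j^2m$ are tight. This only concerns case (H). Let $H$ be the logarithm of a height function satisfying \eqref{em} for the uniform measure on $\cS\sqcup\cS^{-1}$, with $a$ small. Let $w$ be a uniform word of the corresponding length $k_0$; its law is symmetric. For large $j$ we have $|H\circ f_w-H|\le C_1$ and, by Jensen's inequality, $\E(H\circ f_w-H)\le-1$ outside a fixed compact set.

For large $R$, put $H_R=\max(H,R)$ and $b_w=H_R\circ f_w-H_R$. Since $b_{w^{-1}}\circ f_w=-b_w$ and $\|(f_w)_*\pi_j-\pi_j\|\to0$, we have $\int\E b_w\,d\pi_j\to0$. The function $\E b_w$ is at most $C_1$ everywhere, is at most $-1$ on $\{H>R+C_1\}$, and vanishes on $\{H\le R-C_1\}$. Thus
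$$\limsup_j\pi_j\{H>R+C_1\}\le\frac{C_1}{1+C_1}\limsup_j\pi_j\{H>R-C_1\}.$$
Iterating this inequality proves the claim.

\noindent{\bf Step 2.} By \cite{Ge,Ta}, after passing to a subsequence, there is a measure $\tau$ on the unit cotangent bundle such that $\langle P\psi_j,\psi_j\rangle\to\int\sigma_P\,d\tau$ for every compactly supported classical pseudodifferential operator $P$ of order $0$, where $\sigma_P$ is the principal symbol. By Step 1, $\tau$ is a probability measure.

For an admissible metric $q$, put $\|\omega\|_q^2=\int|\omega|_q^2\,dm$ for $1$-forms $\omega$. Let $\mathcal E$ be the $L^2$-closure of the differentials of compactly supported Lipschitz functions, and $\Pi_q$ the orthogonal projection onto $\mathcal E$. We claim that for any continuous $1$-form $\alpha$ of compact support,
\begin{equation}\label{hodge}
\lim_j\|\Pi_q(\psi_j\alpha)\|_q^2=\int\Phi_{\alpha,q}\,d\tau,\quad\text{where }\ \Phi_{\alpha,q}(\xi)=\frac{\langle\alpha,\xi\rangle_q^2}{|\xi|_q^2}.
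\end{equation}
Since $\|\Pi_q\omega\|_q^2=\|\omega\|_q^2-\op{dist}_q(\omega,\mathcal E)^2$, uniform approximation reduces the claim to smooth $\alpha$ and $q$. Let $P$ be a properly supported operator of order $0$ whose symbol at $\xi$ is the $q$-orthogonal projection onto $\br\xi$. Let $d^*$ be the formal adjoint of $d$ for $\|\cdot\|_q$. Then $dP$ and $d^*(1-P)$ have order $0$. Put $\omega_j=\psi_j\alpha$ and $\omega_j'=\Pi_q\omega_j-P\omega_j$. We have $d\omega_j'=-dP\omega_j$ and $d^*\omega_j'=d^*(1-P)\omega_j$. By ellipticity of $(d,d^*)$, the weakly null sequence $\omega_j'$ is locally bounded in $W^{1,2}$, so it tends to $0$ locally in $L^2$. Hence $\|\Pi_q\omega_j\|_q^2=\langle P\omega_j,\omega_j\rangle_q+o(1)$, proving \eqref{hodge}.

\noindent{\bf Step 3.} Let $w\in\cS^\ell$, and write $g=g_w$, $f=f_w$ and $\hat g\xi=\xi\circ(Dg)^{-1}$. The pullback $f^*$ maps $\mathcal E$ onto itself. By (P1) and (P2), we have $\|f^*\omega\|_{g^*q}=(1+o(1))\|\omega\|_q$ uniformly in $\omega$, and $f^*(\psi_j\alpha)-\psi_jg^*\alpha\to0$ in $L^2$. So the limit in \eqref{hodge} is the same for $(\alpha,q)$ and for $(g^*\alpha,g^*q)$. In other words,
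\begin{equation}\label{inv}
\int\Phi\circ\hat g\,d\tau=\int\Phi\,d\tau
\end{equation}
for $\Phi=\Phi_{\alpha,q}$. By polarization, a partition of unity and dominated convergence, \eqref{inv} holds for $\Phi(\xi)=b(\xi)/|\xi|_q^2$, where $b$ is any bounded continuous field of quadratic forms. It then holds for
$$\log\frac{|\xi|_{q'}^2}{|\xi|_q^2}=\int_0^1\frac{|\xi|_{q'}^2-|\xi|_q^2}{(1-u)|\xi|_q^2+u|\xi|_{q'}^2}\,du$$
whenever $q$ and $q'$ are admissible. Taking $\Phi(\xi)=\log(|\hat g^{-1}\xi|/|\xi|)$, we obtain
$$\int\Big(\log\frac{|\hat g\xi|}{|\xi|}+\log\frac{|\hat g^{-1}\xi|}{|\xi|}\Big)\,d\tau=0.$$
As $g$ preserves volume, $|\hat g^{\pm1}\xi|/|\xi|=\Jac(D(g^{\pm1})|_{\ker\xi})$. By \eqref{ue}, the $\mu^\ell$-average of the left side is at least $2$. This is a contradiction.
\end{proof}

Let $\cL$ be the operator on densities given by $(\cL\psi)m=\E_\rho(f_w)_*(\psi m)$.

\begin{corollary}\label{ac}
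There exists $\theta<1$ such that, for all small $\e$, the norm of $\cL$ on functions of mean zero in $L^2(m)$ is at most $\theta$. Moreover, there is a unique absolutely continuous stationary measure $hm$. It satisfies $\|h-1\|_2\le C\e$, and $h>0$ almost everywhere.
\end{corollary}
\begin{proof}
Let $\psi$ be a unit vector of mean zero, and put $\psi_w=\psi\circ f_w^{-1}$. For independent words $w,w'$ of law $\rho$, Proposition \ref{gap} gives
$$\|\E\psi_w\|_2^2=\E\|\psi_w\|_2^2-\tfrac12\E\|\psi_w-\psi_{w'}\|_2^2\le1+C\e-c,$$
because $\rho$ charges the empty word and each letter. As $\|\cL\psi-\E\psi_w\|_2\le C\e$, the first claim follows.

The operator $\cL$ preserves integrals, and $\|\cL1-1\|_2\le C\e$. So $h=\lim_k\cL^k1$ exists and $\|h-1\|_2\le C\e$. Since $\cL$ does not increase $L^1$ norms, $\cL^k\psi\to(\int\psi\,dm)h$ for every $\psi\in L^1$. Thus $h$ is the only probability density fixed by $\cL$. The analogous operator for $\mu$ commutes with $\cL$, so it also fixes $h$.

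Finally, let $O=\{h=0\}$. Then $m(O)\le1/2$, and $f_s^{-1}O\subset O$ up to a null set by stationarity. Hence $\|1_O\circ f_s-1_O\|_2^2\le C\e\,m(O)$. Proposition \ref{gap}, applied to $1_O-m(O)$, forces $m(O)=0$ when $\e$ is small.
\end{proof}

\section{Convexity of Gaussian information}
In this section $\lambda$ is a compactly supported probability measure on $\br^n$, and the constants $c,C$ do not depend on $\lambda$. Let $X$ have law $\lambda$, and let $N$ be an independent standard Gaussian vector. For a positive definite matrix $Q$, set
$$Y=Q^{1/2}X+N,\qquad\mathcal I(\lambda,Q)=I(X;Y),\qquad\Sigma=\op{Cov}(X\,|\,Y),\qquad S=Q^{1/2}\Sigma Q^{1/2}.$$
We regard $S$ as a function of $y$. If $p$ is the density of $Y$, then
\begin{equation}\label{score}
\nabla\log p=-\E(N\,|\,Y),\qquad S=\op{Cov}(N\,|\,Y)=\op{Id}+\nabla^2\log p,
\end{equation}
and $-\nabla S$ is the third conditional central moment of $N$. By the conditional Jensen inequality, every moment of $\nabla\log p(Y)$, $S(Y)$ and $\nabla S(Y)$ is bounded independently of $\lambda$ and $Q$. We use these bounds without further comment.

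\begin{lemma}\label{calc}
The derivative of $\mathcal I(\lambda,Q)$ in a symmetric direction $B$ is $\frac12\E\tr(B\Sigma)$. If $A$ is symmetric and commutes with $Q$, and $F$ is a polynomial on symmetric matrices, then along the path $Qe^{uA}$,
$$\frac d{du}\E F(S)=\E\Big[DF(S)\Big(\frac{AS+SA}2-SAS\Big)+\frac12\sum_{i,j}A_{ij}\,D^2F(S)(\partial_iS,\partial_jS)\Big].$$
\end{lemma}
\begin{proof}
Put $\Lambda(z,Q)=\log\int e^{\langle z,x\rangle-\langle Qx,x\rangle/2}\,d\lambda(x)$. The vector $Z=Q^{1/2}Y$ has density $e^\Lambda\gamma_Q$, where $\gamma_Q$ is the centered Gaussian density of covariance $Q$. In this proof $\nabla$ refers to the variable $z$. We have $\nabla\Lambda=\E(X\,|\,Z)$, $\nabla^2\Lambda=\Sigma$, and
\begin{equation}\label{If}
\mathcal I(\lambda,Q)=\tfrac12\E\langle QX,X\rangle-\E\Lambda(Z,Q).
\end{equation}
All derivatives of $\Lambda$ are bounded, which justifies the computation below.

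Let $D_B$ be the derivative in $Q$, and $L_B=\frac12\sum B_{ij}\partial_{z_i}\partial_{z_j}$. Then $D_B\gamma_Q=L_B\gamma_Q$ and $D_Be^\Lambda=-L_Be^\Lambda$. Integration by parts gives $D_B\E\phi(Z,Q)=\E\,\mathcal A\phi$, where
$$\mathcal A\phi=D_B\phi+L_B\phi+\langle B\nabla\Lambda,\nabla\phi\rangle.$$
The equation for $e^\Lambda$ reads $D_B\Lambda+L_B\Lambda+\frac12\langle B\nabla\Lambda,\nabla\Lambda\rangle=0$. It gives $\mathcal A\Lambda=\frac12\langle B\nabla\Lambda,\nabla\Lambda\rangle$, and the first claim follows from \eqref{If}. Differentiating the same equation twice in $z$ gives $\mathcal A\Sigma=-\Sigma B\Sigma$. The second claim follows by the chain rule, with $B=Q^{1/2}AQ^{1/2}$, $S=Q^{1/2}\Sigma Q^{1/2}$ and $z=Q^{1/2}y$.
\end{proof}

\begin{lemma}[\cite{AL}]\label{kp}
Let $(X_0,X_1)$ be a bounded random vector in $\br^n\times\br^n$, and $(X_0',X_1')$ any vector with the same law on the same probability space. Suppose that $|X_1-X_1'|\ge|X_0-X_0'|$ almost surely for every such coupling. Then $I(X_1;X_1+N)\ge I(X_0;X_0+N)$.
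\end{lemma}
\begin{proof}
Apply Lemma \ref{calc} in $\br^{2n}$, with $Q=(1-u)\op{Id}\oplus\,u\op{Id}$ for $0<u<1$. The derivative of $\mathcal I$ in $u$ is
$$\tfrac12\E\big[\tr\op{Cov}(X_1\,|\,Y)-\tr\op{Cov}(X_0\,|\,Y)\big].$$
This is non-negative, since the trace of a covariance is half the mean square distance between two independent samples. By \eqref{If}, $\mathcal I$ is continuous at $u=0$ and $u=1$.
\end{proof}

We write $S_t$ and $p_t$ for the objects attached to $Q=e^t\op{Id}$, and $\Av=\frac1T\int_0^T dt$ for $T\ge1$.

\begin{proposition}\label{convex}
For any $R>0$ there exist $c,C>0$ such that, for any symmetric $A$ with $\|A\|\le R$,
$$\Av\big[\mathcal I(\lambda,e^te^A)-\mathcal I(\lambda,e^t)\big]\ge\Av\Big[\tfrac12\E\tr(AS_t)+c\big(\E\|[A,S_t]\|^2\big)^2\Big]-\frac CT.$$
\end{proposition}
\begin{proof}
Let $Q=e^te^{uA}$ and $K(t,u)=\E\|[A,S]\|^2$. Lemma \ref{calc} gives
$$\partial_u\mathcal I=\tfrac12\E\tr(AS),\qquad\partial_u^2\mathcal I=\tfrac12\E\tr(A^2S-ASAS),\qquad\partial_t\E S=\E(S-S^2).$$
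Since $\|[A,S]\|^2=2\tr(A^2S^2-ASAS)$, we obtain the key identity
\begin{equation}\label{key}
\partial_u^2\mathcal I=\tfrac14K+\tfrac12\,\partial_t\,\E\tr(A^2S).
\end{equation}
The last term is the derivative of a bounded function, so its average over $t$ is $O(1/T)$.

We have $0\le K\le C$ and, by Lemma \ref{calc}, $|\partial_uK|\le C$. Hence $K(t,u)\ge K(t,0)/2$ for $0\le u\le K(t,0)/(2C)$, and so
$$\int_0^1(1-u)K(t,u)\,du\ge cK(t,0)^2.$$
Taylor's formula in $u$, together with \eqref{key}, finishes the proof.
\end{proof}

Put $\chi_t=\tr S_t\ge0$ and $\phi_t=\min(\chi_t,1)\,p_t$. The weight discards the places where $\lambda$ looks like an atom at scale $e^{-t/2}$. The next lemma says that what remains is nearly flat when $S_t$ is nearly scalar.

\begin{lemma}\label{flat}
Let $n\ge2$.
\begin{enumerate}
\item We have $\Av\|\nabla\phi_t\|_1\le C\big(\Av\E\|S_t^\circ\|^2+1/T\big)^{1/8}$.
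\item If $\sup_x\lambda(B(x,r))=O(r^\alpha)$ for some $\alpha>0$, then $\liminf_{T\to\infty}\Av\|\phi_t\|_1$ is at least a positive constant depending only on $n$ and $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\zeta=\Av\E\|S_t^\circ\|^2+1/T\le C$, and drop the index $t$. By Lemma \ref{calc},
$$\partial_t\E\|S^\circ\|^2=2\E\langle S^\circ,S-S^2\rangle+\E\sum_i\|(\partial_iS)^\circ\|^2.$$
By the Cauchy-Schwarz inequality, the average of the last term is at most $C\zeta^{1/2}$.

The tensor $\nabla S=\nabla^3\log p$ is symmetric in all three indices. A symmetric tensor of the form $v_i\delta_{jk}$ vanishes: for $j\ne i$, symmetry gives $v_i\delta_{jj}=v_j\delta_{ij}=0$. Therefore $\|\nabla S\|^2\le C\sum_i\|(\partial_iS)^\circ\|^2$, and
$$\Av\E|\nabla\chi|^2\le C\zeta^{1/2}.$$
Integrating by parts and using \eqref{score},
$$\E\big[\chi|\nabla\log p|^2\big]=\E\big[\chi(n-\chi)\big]-\E\langle\nabla\chi,\nabla\log p\rangle.$$
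Now $\chi(n-\chi)=n\tr(S-S^2)+n\|S^\circ\|^2$, and $\E\tr(S-S^2)=\partial_t\E\chi$. Hence $\Av\E[\chi|\nabla\log p|^2]\le C\zeta^{1/4}$. The claim follows, because
$$\|\nabla\phi\|_1\le\E|\nabla\chi|+\big(\E[\chi|\nabla\log p|^2]\big)^{1/2}.$$

(2) The hypothesis gives $\|p_T\|_\infty=O(e^{-\alpha T/2})$. Therefore
$$\mathcal I(\lambda,e^T)\ge-\log\|p_T\|_\infty-C\ge\alpha T/2-O(1).$$
As $\partial_t\mathcal I=\frac12\E\chi$, we get $\liminf\Av\E\chi\ge\alpha$. For any $R\ge1$ we have $\chi\le R\min(\chi,1)+\chi^2/R$, and so $\E\chi\le R\|\phi\|_1+C/R$. Choose $R$ with $C/R\le\alpha/2$.
\end{proof}

\section{Flat parts of a stationary measure}
\begin{proposition}\label{part}
There exist $\beta,C>0$ with the following property. Let $0<\delta<1$, let $\e$ be sufficiently small in terms of $\delta$, and let $\nu$ be a non-atomic stationary measure of an $\e$-perturbation. Then:
\begin{enumerate}
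\item $\|(f_w)_*\nu-\nu\|\le C\sqrt\delta$ for all $w\in\op{supp}\rho$.
\item For arbitrarily small $r>0$, there exist a positive measure $\sigma\le\nu$ and a compactly supported Lipschitz function $\psi\ge0$ such that
$$\sigma(M)=\int\psi\,dm\ge\beta,\qquad r\|\nabla\psi\|_1\le C\delta^{1/16},$$
and $|\int\varphi\,d\sigma-\int\varphi\psi\,dm|\le Cr\op{Lip}(\varphi)$ for all bounded Lipschitz $\varphi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $q$ and $A_w$ be given by Proposition \ref{bal} for this $\delta$. As $q\in\mathcal Q(D)$, the operators $A_w$ for $w\in\op{supp}\rho$, and the distortion between $q$ and $q_0$, are bounded independently of $\delta$.

\noindent{\bf Step 1: coordinates.}
For small $r_0>0$, choose a countable Borel partition $\cP$ of $M$ such that each $P\in\cP$ lies in a ball $B(x_P,r_0\inj(x_P))$. By \eqref{inj} and the finiteness of the volume, we can arrange that only $O(e^{Ck})$ pieces meet $B(x_0,k)$. Since $\int d(x,x_0)\,d\nu<\infty$ by Corollary \ref{frost}, the partition $\cP$ has finite entropy for $\nu$. The same is true for each $(f_w)_*\nu\le\nu/\rho(w)$. Hence
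$$\cR=\bigvee_{w\in\op{supp}\rho}f_w^{-1}\cP$$
has finite entropy $H_\nu(\cR)$. Each $f_w\cR$ refines $\cP$, including $\cR$ itself.

Define a bounded Borel map $\iota:M\to\br^n$ whose restriction to $P$ is $\exp_{x_P}^{-1}$ followed by a linear isometry $(T_{x_P}M,q)\to\br^n$. For $E\in\cR$ with $E\subset P$, let $A_{w,E}$ be the symmetric matrix of $A_w(x_P)-\delta\op{Id}$ in these coordinates. By (P2) and the uniform continuity of $q$, if $r_0$ and $\e$ are small in terms of $\delta$, then
\begin{equation}\label{lip}
|\iota f_wx-\iota f_wy|\ge|e^{A_{w,E}/2}(\iota x-\iota y)|\qquad(x,y\in E,\ w\in\op{supp}\rho).
\end{equation}
These choices do not depend on $\nu$. When $\nu(E)>0$, let $\nu_E$ be the normalized restriction of $\nu$ to $E$, and put $\lambda_E=\iota_*\nu_E$.

\noindent{\bf Step 2: stationarity.}
Consider the noisy observation $O_t(x)=(\cP(x),e^{t/2}\iota x+N)$, and let $X$ have law $\nu$. The pair $(\cP(x),\iota x)$ determines $x$. So for fixed $w\in\op{supp}\rho$, the chain rule and \eqref{lsc} give, as $t\to\infty$,
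\begin{align*}
I(X;O_t(f_wX))&=I(\cR(X);O_t(f_wX))+\sum_E\nu(E)\,\mathcal I((\iota f_w)_*\nu_E,e^t)\\
&=H_\nu(\cR)+\sum_E\nu(E)\,\mathcal I((\iota f_w)_*\nu_E,e^t)+o(1).
\end{align*}
Now let $\mathbf w$ be an independent word of law $\rho$, and put $J=I(\mathbf w;f_{\mathbf w}X)$. As $f_{\mathbf w}X$ has law $\nu$, the chain rule and \eqref{lsc} also give
$$I(X;O_t(X))=I((\mathbf w,X);O_t(f_{\mathbf w}X))=J+\sum_w\rho(w)\,I(X;O_t(f_wX))+o(1).$$
By \eqref{lip} and Lemma \ref{kp}, $\mathcal I((\iota f_w)_*\nu_E,e^t)\ge\mathcal I(\lambda_E,e^te^{A_{w,E}})$. The terms $H_\nu(\cR)$ cancel, and we get
$$J+\sum_E\nu(E)\,\E_\rho\big[\mathcal I(\lambda_E,e^te^{A_{w,E}})-\mathcal I(\lambda_E,e^t)\big]\le o(1),$$
where the error is bounded for $t\ge0$.

Let $S_{E,t}$, $\chi_{E,t}$ and $\phi_{E,t}$ be the objects of Section 6 for $\lambda_E$. Average the last inequality over $t$ and apply Proposition \ref{convex}. The linear terms contribute $O(\delta)$, since $\|\E_\rho A_{w,E}\|\le C\delta$. We bound the commutator terms from below by Proposition \ref{bal} and Jensen's inequality. As $T\to\infty$, this yields
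\begin{equation}\label{main}
J+c\sum_E\nu(E)\big(\Av\E\|S_{E,t}^\circ\|^2\big)^2\le C\delta+o(1).
\end{equation}
Since $J$ is the $\rho$-average of the relative entropies of $(f_w)_*\nu$ with respect to $\nu$, Pinsker's inequality proves (1).

\noindent{\bf Step 3: choice of a scale.}
By Corollary \ref{frost}, Lemma \ref{flat}(2) applies to each $\lambda_E$ with $\alpha=\kappa/2$. Denote its constant by $4\beta$. Fix a finite family $\cR_0\subset\cR$ of total mass at least $3/4$, and set
$$a(t)=\sum_{E\in\cR_0}\nu(E)\|\phi_{E,t}\|_1,\qquad b(t)=\sum_{E\in\cR_0}\nu(E)\|\nabla\phi_{E,t}\|_1.$$
Then $a\le1$ and $\liminf\Av a\ge3\beta$, so the set $\{t:a(t)\ge2\beta\}$ has lower density at least $\beta$. By \eqref{main}, Lemma \ref{flat}(1) and Jensen's inequality, $\limsup\Av b\le C\delta^{1/16}$. By Markov's inequality, there are arbitrarily large $t$ with $a(t)\ge2\beta$ and $b(t)\le C\delta^{1/16}$. For such $t$, put $r=e^{-t/2}$.

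For each $P$, the inverse of $\iota|_P$ extends to a smooth $C$-bi-Lipschitz chart $\Theta_P$ on an open ball containing $\overline{\iota(P)}$. Fix a smooth function $0\le\eta_P\le1$, compactly supported in that ball and equal to $1$ near $\overline{\iota(P)}$. With $E=\cR(X)$, $P=\cP(X)$ and $Y=r^{-1}\iota X+N$, consider the random weight
$$\omega=1_{\{E\in\cR_0\}}\,\eta_P(rY)\,\min(\chi_{E,t}(Y),1)\in[0,1].$$
Let $\sigma$ and $\psi m$ be the laws of $X$ and of $\Theta_P(rY)$, weighted by $\omega$. Then $\sigma\le\nu$, and both measures have mass $a(t)-o(1)\ge\beta$. When $\omega\ne0$, the two points are at distance at most $Cr|N|$, which gives the estimate for Lipschitz functions.

In the chart $\Theta_P$, the contribution of $E$ to $\psi m$ has Lebesgue density $\nu(E)\eta_P(z)r^{-n}\phi_{E,t}(z/r)$. Only finitely many charts and cutoffs occur, and they do not depend on $r$. Hence $r\|\nabla\psi\|_1\le Cb(t)+o(1)$ as $t\to\infty$. This proves (2).
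\end{proof}

\section{Absolute continuity and conclusion}
\begin{proposition}\label{fin}
For all sufficiently small $\e$, no non-atomic stationary measure is singular with respect to $m$.
\end{proposition}
\begin{proof}
Let $K_R$ be the heat operator of $M$ at time $R^2$, for $0<R\le1$. As $M$ is complete with Ricci curvature bounded below, $K_R$ is a symmetric Markov operator, and
\begin{equation}\label{heat}
\op{Lip}(K_R\varphi)\le CR^{-1}\|\varphi\|_\infty,\qquad\|K_R\psi-\psi\|_1\le CR\|\nabla\psi\|_1;
\end{equation}
see \cite{Le}. We choose the parameters in the following order. First fix $k$ with $6\theta^k<\beta/2$. Then take $\delta$ small in terms of $k$, and $\e$ small in terms of $k$ and $\delta$.

Suppose that $\nu$ is non-atomic, stationary and singular. Take $r,\sigma,\psi$ from Proposition \ref{part}, and put $R=r\delta^{-1/32}$. Let $v$ be the density of $K_R\nu$. For $w$ in the support of the convolution power $\rho^k$, put $\psi_w=\psi\circ f_w^{-1}$. We identify absolutely continuous measures with their densities. By \eqref{heat}, (P1) and Proposition \ref{part}(2),
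\begin{align*}
\|K_R(f_w)_*\sigma-K_R(f_w)_*(\psi m)\|_1&\le C_kr/R,\\
\|K_R(f_w)_*(\psi m)-K_R\psi_w\|_1&\le C_k\e,\\
\|K_R\psi_w-\psi_w\|_1&\le C_k\delta^{1/16}R/r.
\end{align*}
The function $K_R(f_w)_*\sigma$ has integral at least $\beta$ and is bounded above by $K_R(f_w)_*\nu$. By Proposition \ref{part}(1), the latter is within $C_k\sqrt\delta$ of $v$ in $L^1$. Therefore
$$\int\sqrt{\psi_wv}\,dm\ge\int\min(\psi_w,v)\,dm\ge\beta-C_k(\delta^{1/32}+\e)\ge\beta/2.$$

By (P1), $\E_{\rho^k}\sqrt{\psi_w}\le2\cL^k\sqrt\psi$. Put $a=\int\sqrt\psi\,dm\le1$. Since $\|\sqrt\psi\|_2\le1$ and $\|h\|_2\le2$, Corollary \ref{ac} gives $\|\cL^k\sqrt\psi-ah\|_2\le3\theta^k$. Averaging the previous inequality over $w$, we get
\begin{equation}\label{last}
\beta/2\le6\theta^k+2\int h\sqrt v\,dm.
\end{equation}
As $\nu$ is singular, there are open sets $O$ of arbitrarily small volume with $\nu(O)=1$. For each of them $\int_{M\setminus O}v\,dm\to0$ as $r\to0$, and
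$$\int h\sqrt v\,dm\le\|h1_O\|_2+\|h\|_2\Big(\int_{M\setminus O}v\,dm\Big)^{1/2}.$$
So the integral in \eqref{last} tends to $0$ with $r$. This contradicts the choice of $k$.
\end{proof}

\noindent{\bf Proof of Theorems \ref{mt} and \ref{dm}.}
Let $\nu_f=hm$ be as in Corollary \ref{ac}. The maps $f_s$ preserve the class of $m$, so the absolutely continuous and singular parts of a stationary measure both satisfy the stationarity equation. For a non-atomic stationary measure, the singular part vanishes by Proposition \ref{fin}. The measure is then $\nu_f$ by Corollary \ref{ac}. This proves (1).

Suppose that $x$ has an infinite forward orbit. By Lemma \ref{two}, the averages in (2) are tight, and any limit $\nu$ is stationary. Suppose that $\nu$ has atoms, and let $F$ be the finite set of atoms of maximal mass. Stationarity gives $f_s^{-1}F\subset F$, so $f_sF=F$ for all $s$, and $x\notin F$. By Lemma \ref{two},
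$$\limsup_k\E_{\mu^k}\,d(f_wx,F)^{-\kappa}\le\sum_{y\in F}\limsup_k\E_{\mu^k}\,d(f_wx,f_wy)^{-\kappa}<\infty.$$
Hence $\nu(F)=0$, a contradiction. So $\nu$ is non-atomic, and (2) follows from (1).

The uniform measure on $F_j$ is invariant, and the sum of the squares of its atoms is $1/\#F_j$. By Corollary \ref{frost}, these measures are tight and all their limits are non-atomic. By (1), they converge to $\nu_f$, which is then invariant. If there are infinitely many finite orbits, we may take for $F_j$ a union of $j$ of them. This proves (3).

An infinite forward invariant set contains an infinite forward orbit or infinitely many finite orbits. By (2) or (3), its closure contains $\op{supp}\nu_f=M$. This proves (4). Theorem \ref{mt} is (4) in case (H), with $\mu$ uniform on $\cS$. \qed

\begin{thebibliography}{99}
\bibitem{AL} G. Aishwarya and D. Li, \emph{The Kneser-Poulsen phenomena for entropy}, arXiv:2409.03664.
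\bibitem{BH} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, and \emph{Effective equidistribution of random walks on simple homogeneous spaces}, preprints.
\bibitem{BZ} T. B\'enard and Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.
\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).
\bibitem{BEFR} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.
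\bibitem{BLOR} A. Brown, H. Lee, D. Obata and Y. Ruan, \emph{Absolute continuity of stationary measures for random surface dynamics}, arXiv:2510.26194; see also arXiv:2409.18252.
\bibitem{BR} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).
\bibitem{Ch} P. N. Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, preprint (2020).
\bibitem{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.
\bibitem{DDZ} J. DeWitt, D. Dolgopyat and Z. Zhang, \emph{Ergodicity of (co)expanding on average random dynamical systems}, arXiv:2605.21199.
\bibitem{DS} S. Donaldson and D. Sullivan, \emph{Quasiconformal 4-manifolds}, Acta Math. 163 (1989).
\bibitem{El} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013).
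\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.
\bibitem{Ge} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).
\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory 51 (2005).
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem{Le} M. Ledoux, \emph{A simple analytic proof of an inequality by P. Buser}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem{LO} M. Lee and H. Oh, \emph{Topological proof of Benoist-Quint's orbit closure theorem for $\op{SO}(d,1)$}, J. Mod. Dyn. 15 (2019).
\bibitem{PP} M. Payar\'o and D. Palomar, \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory 55 (2009).
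\bibitem{St} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).
\bibitem{Ta} L. Tartar, \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
\end{thebibliography}

\end{document}
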